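\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\bE}{\mathbf E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
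\newcommand{\fm}{\mathfrak m}
\newcommand{\dd}{\mathsf d}
\newcommand{\bx}{\mathbf x}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title[Particle-based reaction-diffusion at fixed density]{Hydrodynamics and macroscopic fluctuations for particle-based stochastic reaction-diffusion models at fixed density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mean-field and kinetic limits of particle-based stochastic reaction-diffusion (PBSRD) models make the reactions between individual molecules weak or rare. Here the density, the binding rates and the reaction radii stay fixed while the domain grows. For complex balanced binding networks in dimension $d\ge3$, supplemented by slow irreversible reactions, we prove convergence to a cross-diffusion system for as long as that system has a smooth positive solution. Its transport matrix solves a many-body cell problem. Already for $A+B\leftrightarrows C$, this matrix differs from the predictions of both the mass-action equations and the nonlocal mean-field equations. In the absence of slow reactions we also prove that the probability of following any smooth path of local equilibria is governed by the action of macroscopic fluctuation theory. No smallness assumption is made.
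\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large-scale behavior of particle-based stochastic reaction-diffusion (PBSRD) models with fixed physical parameters. We work with the volume reactivity model, which generalizes that of Doi \cite{Doi}. Molecules are Brownian point particles. Single molecules and nearby pairs react at prescribed rates, and the products are placed at random near the substrates.

Much of the rigorous theory of this model concerns a large-population limit, in which the density is multiplied by a parameter $\gamma\to\infty$ and the pair rates are divided by $\gamma$. The concentrations then converge to the solution of a system of partial integro-differential equations (PIDEs) \cite{LLN,IMS22}. For short-range kernels these are close to the usual mass-action equations \cite{IMS21}. Heldman, Isaacson, Ma and Spiliopoulos \cite{HIMS} identified the Gaussian correction of order $\gamma^{-1/2}$. In this regime every molecule has many partners within its reaction radius. Reaction-diffusion equations have also been derived by slowing down the reactions \cite{DFL} or by shrinking the reaction radius \cite{HR}. In all of these limits a molecule reacts a bounded number of times per unit of macroscopic time.

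A model calibrated to a given chemical system has none of these parameters to adjust. It is therefore natural to ask which equation, and which noise, describe the model itself when it is viewed from far away. We study this question on a torus of side $N$, over times of order $N^2$. Each molecule then binds and unbinds of the order of $N^2$ times, often with the same partner, and the resulting correlations do not disappear.

We prove that the concentrations $u=(u_1,\dots,u_J)$ stay in local chemical equilibrium and solve
\begin{equation}\label{eq:pde}
\partial_t\Pi u=\dv\big(\sigma(u)\nabla\log u\big)+\Pi R(u).
\end{equation}
Here $\Pi$ projects onto the quantities conserved by the binding reactions. The term $R$ accounts for additional reactions with rates of order $N^{-2}$, such as the catalytic step of an enzyme. The matrix $\sigma$ is smooth and positive, and is determined by a cell problem on the space of infinite configurations. When $R=0$ we also prove that macroscopic fluctuations have the exponential probabilities formally associated with
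\begin{equation}\label{eq:spde}
\partial_t\Pi u=\dv\Big(\sigma(u)\nabla\log u+N^{-d/2}\sqrt{2\sigma_s(u)}\;\dot{\mathsf W}\Big).
\end{equation}
In this formula $\sigma_s$ is the symmetric part of $\sigma$ and $\dot{\mathsf W}$ is space-time white noise. This is the prediction of macroscopic fluctuation theory \cite{MFT}. To our knowledge, neither result was known for an off-lattice bimolecular model with fixed rates.

Equations of the form \eqref{eq:pde} are familiar from the rapid buffer approximation \cite{WK} and from Michaelis--Menten kinetics with diffusion. They have been derived from mass-action PDEs, see \cite{BPR,TT}. Our results show that the particle model produces the same structure but, in general, a different transport matrix.

The difficulty is that a reaction displaces conserved quantities, so that the model is of non-gradient type. The classical method for such systems is due to Varadhan \cite{Var} and Quastel \cite{Qu}. It was combined with Yau's relative entropy method \cite{Yau} in \cite{FUY}, and extended to large deviations in \cite{Qu95,QRV}. It rests on a description of closed forms, which is normally deduced from a sharp spectral gap estimate \cite{KL,BS}. Quantitative homogenization gives another route. It was developed for a single species in the continuum by Giunti, Gu and Mourrat \cite{GGM}, and for exclusion processes by Funaki, Gu and Wang \cite{FGW}. These works do not cover our model. It has unbounded rates, a varying number of particles and several conservation laws, and it may have absorbing states.

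We keep Varadhan's language of forms, but use no spectral gap for the reactions. Closed forms are analyzed one Poisson chaos at a time, and Hardy's inequality controls the coupling between consecutive degrees. Expansions by degree were used for related purposes in \cite{LY,Savu}, and our proof that $\sigma$ is smooth follows Landim, Olla and Varadhan \cite{LOV}. We then take a weak limit of the logarithmic gradient of the law of the process, in the spirit of two-scale convergence \cite{Al}. This limit solves the cell problem automatically, so the reference measure in the relative entropy needs no corrector. The last step is a weak-strong uniqueness argument for Young measures, similar in form to \cite{BDS}.

Several questions are left open. The proof needs $d\ge3$. An exchange reaction $A+B\leftrightarrows C+D$ is covered if it proceeds through a bound intermediate, but not as an isolated one-step fast reaction. Our fluctuation theorem gives the exact exponential rate near every smooth path of positive local equilibria. It is not a large deviation principle for arbitrary sets of paths, and we do not prove a central limit theorem at fixed density.

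Section~\ref{S:example} describes the results for $A+B\leftrightarrows C$. Sections~\ref{S:notation} and~\ref{S:model} contain the notation and the assumptions, and Section~\ref{S:main} states the theorems. The cell problem is set up in Section~\ref{S:forms}. The hydrodynamic limit is proved in Section~\ref{S:hydro} and the fluctuation theorem in Section~\ref{S:ldp}. The Fock space arguments are collected in two appendices.

\section{Summary of results for the $A+B\leftrightarrows C$ reaction}\label{S:example}

Let $K\ge0$ be even, bounded and compactly supported, with $k_+=\int K>0$. The Doi kernel, a multiple of the indicator of a ball, is allowed. An $A$ at $x$ and a $B$ at $y$ bind at rate $K(x-y)$ and form a $C$ at $\kappa x+(1-\kappa)y$, where $\kappa\in[0,1]$. A $C$ unbinds at rate $k_->0$. The products have the same weighted center, and their separation has density $K/k_+$.

In the limit, $k_-u_C=k_+u_Au_B$ and
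\begin{align*}
\partial_t(u_A+u_C)&=\dv\big(\sigma_{AA}\nabla\log u_A+\sigma_{AB}\nabla\log u_B\big),\\
\partial_t(u_B+u_C)&=\dv\big(\sigma_{BA}\nabla\log u_A+\sigma_{BB}\nabla\log u_B\big).
\end{align*}
The matrix $\sigma$ is symmetric. Write $\sigma[p]$ for its quadratic form at $p=(p_A,p_B)\in\R^{2d}$, and put $b=(1-\kappa)p_A-\kappa p_B$. The formal long-wave limits of the mass-action PDEs and of the mean-field PIDEs have the same form, with $\sigma$ replaced by
\begin{align*}
\sigma_{\rm MA}[p]&=D_Au_A|p_A|^2+D_Bu_B|p_B|^2+D_Cu_C|p_A+p_B|^2,\\
\sigma_{\rm MF}[p]&=\sigma_{\rm MA}[p]+u_Au_B\int K(y)(b\cdot y)^2\,dy,
\end{align*}
respectively. Neither is the limit of the particle model.

\begin{proposition}\label{P:strict}
At all positive equilibrium concentrations, and whenever $b\neq0$,
\[
\sigma_{\rm MA}[p]<\sigma[p]<\sigma_{\rm MF}[p].
\]
If $u$ is replaced by $\gamma u$ and $K$ by $K/\gamma$, the resulting matrix $\sigma^\gamma$ satisfies $\gamma^{-1}\sigma^\gamma=\sigma_{\rm MF}+O(\gamma^{-1})$.
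\end{proposition}

Thus binding and unbinding do transport mass, but less efficiently than mean-field theory predicts.

Now regard $A$ as a substrate and $B$ as an enzyme. Let $C$ also turn into $B$ and an inert product, at rate $k_{\rm cat}N^{-2}$. The first equation then acquires the Michaelis--Menten sink
\[
-k_{\rm cat}u_C=-k_{\rm cat}(u_B+u_C)\frac{u_A}{k_-/k_++u_A}.
\]

\section{Notation and preliminary definitions}\label{S:notation}

Throughout, $d\ge3$, and there are $J$ species with diffusivities $D_1,\dots,D_J>0$. A particle is a pair $(x,j)$ of a position and a species. Positions lie in $\R^d$ or in $\T_N=(\R/N\mathbb Z)^d$. The unit torus is $\T^d$.

A configuration $\eta$ is a locally finite sum of point masses $\delta_{(x,j)}$. We write $|\eta|$ for its number of particles, $\eta(B)$ for the number located in $B$, and $[\eta]\in\mathbb N^J$ for the vector of species counts. For $v\in[0,\infty)^J$ we put $v^\eta=\prod_jv_j^{[\eta]_j}$. The translate of $\eta$ by $y$ is $\eta^y$, and $\tau_y\eta=\eta^{-y}$ is the configuration seen from $y$. A function is \emph{local} if it depends only on the particles in a bounded set. For large $N$ it is also a function on configurations in $\T_N$.

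The Poisson law with constant intensities $u\in[0,\infty)^J$ is $\pi_u$, with expectation $\E_u$. We fix $c\in(0,\infty)^J$, and write $\pi=\pi_c$ and $\E_\pi=\E_c$. Operations on vectors are componentwise, and $v$ always denotes $u/c$.

Laws on $\T_N$ are identified with their densities with respect to $\pi$. We write $\E_f$ for the expectation under a density $f$, and $H(f|\psi)=\E_f\log(f/\psi)$. The \emph{entropy inequality} is $\E_fG\le H(f|\psi)+\log\E_\psi e^G$. We use the Mecke formula and the chaos expansion in the form given in \cite[Chapters 4 and 18]{LP}.

\begin{definition}
Fix $r>0$, and let $B_r$ be the ball of radius $r$ about the origin. A \emph{complex} is a configuration $z$ in $B_r$ with $|z|\le2$. A finite measure $\lambda$ on pairs of complexes $(z,z')$ is \emph{admissible} if, on $\{|z|=2\}$, the separation of the two particles of $z$ has a bounded Lebesgue density under $\lambda$, and the same is true of $z'$.
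\end{definition}

\section{The model and assumptions}\label{S:model}

\subsection{Generator and process level description}
An admissible measure $\lambda$ defines a jump generator $L_\lambda$ through
\begin{equation}\label{eq:gen}
\E_\pi[G\,L_\lambda F]=\int_{\T_N}\int\E_\pi\Big[G(\eta+z^y)\big(F(\eta+z'^y)-F(\eta+z^y)\big)\Big]\lambda(dz,dz')\,dy .
\end{equation}
By the Mecke formula this is a volume reactivity generator. Indeed, under $\lambda(dz,dz')\,dy$ the substrates $z^y$ have a bounded Lebesgue density, which we write as $c^zK(z^y)$. Each group of substrates present in the system reacts at rate $K$. The placement law of the products is the conditional law of $z'^y$ given $z^y$. Discontinuous kernels and delta-function placements are allowed, and need no mollification.

\subsection{Assumptions}

\begin{assumption}[Fast reactions]\label{A:fast}
There is a finite measure $\nu$ on cycles of complexes $\omega=(z_0,\dots,z_m)$, with $z_m=z_0$ and $|z_0|\le1$. The sum over $0\le k<m$ of the images of $\nu$ under $\omega\mapsto(z_k,z_{k+1})$ is admissible. We denote its generator by $L_{\rm fast}$.
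\end{assumption}

Shorter cycles are included by repeating a complex. Decomposability into closed cycles is a spatial form of complex balance \cite{HJ}. Taking $G=1$ in \eqref{eq:gen} shows that it makes $\pi$ invariant. The case $m=2$ consists of all networks with bounded finite-range kernels that are in detailed balance with respect to $\pi$, and in which every reaction has a side with at most one molecule. For the example of Section~\ref{S:example} we take $k_-c_C=k_+c_Ac_B$ and
\begin{equation}\label{eq:excycle}
z_0=\delta_{(0,C)},\qquad z_1=\delta_{((1-\kappa)y,A)}+\delta_{(-\kappa y,B)},\qquad\nu=c_Ac_BK(y)\,dy .
\end{equation}

\begin{assumption}[Slow reactions]\label{A:slow}
The measure $\lambda$ is admissible, and $\min(|z|,|z'|)\le1$ holds $\lambda$-a.e.
\end{assumption}

No balance condition is imposed on $\lambda$. In macroscopic time, the process $\eta_t$ on $\T_N$ has generator
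\[
\cL+L_\lambda,\qquad \cL=N^2\Big(\sum_{(x,j)\in\eta}D_j\Delta_x+L_{\rm fast}\Big).
\]
Only reactions with at most one substrate increase $|\eta|$. Hence $|\eta_t|$ is dominated by a linear birth process with immigration. In particular the process does not explode, and $\sup_{t\le T}|\eta_t|$ has moments of all orders.

The conservation laws of the fast reactions form the space
\[
W=\{\mu\in\R^J:\ \mu\cdot[z_k]=\mu\cdot[z_0]\text{ for all $k$ and $\nu$-a.e. }\omega\}.
\]
Let $\Pi$ be the orthogonal projection onto $W$. The set of equilibria is
\[
\cU=\{u\in[0,\infty)^J:\ v^{z_k}=v^{z_0}\text{ for all $k$ and $\nu$-a.e. }\omega\}.
\]
Its strictly positive elements form the manifold $\cM=\{ce^\mu:\mu\in W\}$. We write $p\in W^d$ as $p=(p_1,\dots,p_J)$ with $p_j\in\R^d$. Finally, the mass-action vector field of the slow reactions is
\[
R(u)=\int v^z\,([z']-[z])\,\lambda(dz,dz').
\]

\section{Main results: hydrodynamic limit and fluctuation theorem}\label{S:main}

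Assumptions~\ref{A:fast} and~\ref{A:slow} are in force from now on. For $u\in\cM$, the transport matrix $\sigma(u):W^d\to W^d$ is defined by the cell problem \eqref{eq:sigma} below. It does not depend on the slow reactions.

\begin{theorem}\label{T:sigma}
The map $\sigma$ is $C^\infty$ on $\cM$, and $p\cdot\sigma(u)p\ge\sum_jD_ju_j|p_j|^2$. If $m=2$, then $\sigma$ is symmetric.
\end{theorem}

In the variable $\mu=\log(u/c)$, equation \eqref{eq:pde} is therefore a quasilinear parabolic system with smooth coefficients. Smooth data give a smooth solution for a positive time \cite{Am}.

For $\mu\in C^\infty([0,T]\times\T^d;W)$ put $\bar u=ce^\mu$. Let $\psi_t$ be the Poisson law on $\T_N$ with intensities $\bar u(t,x/N)$. The empirical concentration is the $\R^J$-valued measure $u^N_t$ on $\T^d$ whose $j$th component is $N^{-d}\sum_{(x,j)\in\eta_t}\delta_{x/N}$. Let $\dist$ be the minimum of $1$ and the bounded Lipschitz distance.

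\begin{theorem}[Hydrodynamic limit]\label{T:hydro}
Suppose that $\bar u$ solves \eqref{eq:pde} on $[0,T]$. Let $f_t$ be the law of $\eta_t$, with $f_0=\psi_0$. Then
\[
\lim_{N\to\infty}\ \sup_{t\le T}N^{-d}H(f_t|\psi_t)=0,\qquad\lim_{N\to\infty}\ \sup_{t\le T}\E\dist(u_t^N,\bar u_t)=0 .
\]
\end{theorem}

Next let $\lambda=0$, and let $\mu$ be any smooth $W$-valued path for which $\int\Pi\bar u_t\,dx$ is constant. By Theorem~\ref{T:sigma}, the elliptic system
\begin{equation}\label{eq:h}
-2\dv\big(\sigma_s(\bar u)\nabla h\big)=\partial_t\Pi\bar u-\dv\big(\sigma(\bar u)\nabla\mu\big)
\end{equation}
has a unique smooth $W$-valued solution $h$ with zero spatial mean. Put
\[
\cI(\bar u)=\int_0^T\!\!\int_{\T^d}\nabla h\cdot\sigma_s(\bar u)\nabla h\,dx\,dt,
\qquad O_\delta=\Big\{\int_0^T\dist(u^N_t,\bar u_t)\,dt<\delta\Big\}.
\]

\begin{theorem}[Macroscopic fluctuations]\label{T:ldp}
Let $\lambda=0$, and let $\BP$ be the law of the process started from $\psi_0$. Then
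\[
\lim_{\delta\to0}\liminf_{N\to\infty}N^{-d}\log\BP(O_\delta)=\lim_{\delta\to0}\limsup_{N\to\infty}N^{-d}\log\BP(O_\delta)=-\cI(\bar u).
\]
\end{theorem}

The functional $\cI$ is the Freidlin--Wentzell action of \eqref{eq:spde}. The path $\bar u$ need not be close to a constant, or to a solution of \eqref{eq:pde}.

\section{On the appropriate space of forms}\label{S:forms}

A \emph{form} $\xi$ has diffusion components $\xi^j(\eta)\in\R^d$, $1\le j\le J$, and cycle components $\xi_k(\omega,\eta)\in\R$, $1\le k<m$. Here $\eta$ is a configuration in $\R^d$. We set $\xi_0=\xi_m=0$ and $\delta_k\xi=\xi_{k+1}-\xi_k$. Sums over $k$ run over $0\le k<m$. For $u\in\cU$ define
\[
\cE_u(\xi,\zeta)=\sum_jD_ju_j\E_u[\xi^j\cdot\zeta^j]-\int v^{z_0}\sum_k\E_u[\xi_k\,\delta_k\zeta]\,d\nu .
\]
The symmetric part of this bilinear form is
\[
\la\xi,\zeta\ra_u=\sum_jD_ju_j\E_u[\xi^j\cdot\zeta^j]+\frac12\int v^{z_0}\sum_k\E_u[\delta_k\xi\,\delta_k\zeta]\,d\nu .
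\]
It defines a Hilbert space $\cH_u$ with norm $\|\cdot\|_u$. We have $|\cE_u(\xi,\zeta)|\le C\|\xi\|_u\|\zeta\|_u$, with $C$ depending only on $m$. Since $|z_0|\le1$, a bounded form satisfies
\begin{equation}\label{eq:lin}
\|\xi\|_u^2\le C(1+|u|)\|\xi\|_\infty^2 .
\end{equation}

Let $\cC$ be the class of functions $F(\eta)=g(\la\phi_1,\eta\ra,\dots,\la\phi_n,\eta\ra)$, where the $\phi_i$ are smooth with compact support, and $g$ is smooth and bounded with bounded derivatives. The formal integral $\Gamma_F(\eta)=\int F(\tau_y\eta)\,dy$ has a well-defined gradient $\dd F$. It is the bounded local form
\[
(\dd F)^j=\nabla_x\Gamma_F(\eta+\delta_{(x,j)})\big|_{x=0},\qquad(\dd F)_k=\Gamma_F(\eta+z_k)-\Gamma_F(\eta+z_0).
\]
The space $\cX_u$ of \emph{exact} forms is the closure of $\{\dd F:F\in\cC\}$ in $\cH_u$. For $p\in W^d$ put $\ell_p(\eta)=\sum_{(x,j)\in\eta}p_j\cdot x$, and define the form $e^p$ by
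\[
(e^p)^j=p_j,\qquad(e^p)_k=\ell_p(z_k)-\ell_p(z_0).
\]

Let $u\in\cM$. By the Lax--Milgram lemma there are unique $\chi_p,\chi_p^*\in e^p+\cX_u$ such that $\cE_u(\chi_p,\zeta)=\cE_u(\zeta,\chi^*_p)=0$ for all $\zeta\in\cX_u$. We define
\begin{equation}\label{eq:sigma}
q\cdot\sigma(u)p=\cE_u(\chi_p,e^q),\qquad p,q\in W^d .
\end{equation}
The orthogonality relations give
\begin{equation}\label{eq:sigma2}
\cE_u(\xi,\chi_q^*)=q\cdot\sigma p\quad\text{for }\xi\in e^p+\cX_u,\qquad\la\chi_p^*,\chi_q^*\ra_u=q\cdot\sigma_sp .
\end{equation}

We next define closed forms. Fix a cube $\Lambda$ and an integer $n$. A \emph{sector} is the set of configurations in $\Lambda$ with given species counts. A \emph{field} on $(\Lambda,n)$ is a family of functions $X^j(x,\eta)$ and $X_k(y,\omega,\eta)$, integrable for $dx\,d\pi$ and $dy\,d\nu\,d\pi$. The arguments satisfy $x\in\Lambda$ and $y+B_r\subset\Lambda$, and $\eta$ is a configuration in $\Lambda$. We require $|\eta|\le n-1$ for $X^j$ and $|\eta|\le n-2$ for $X_k$. A field is a \emph{gradient} if
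\[
X^j=\nabla_xF(\eta+\delta_{(x,j)}),\qquad X_k=F(\eta+z_k^y)-F(\eta+z_0^y)
\]
for a potential $F$ that is $W^{1,1}$ on each sector with at most $n$ particles.

The map from potentials to fields is bounded, by admissibility. By the Poincar\'e inequality it is bounded below on potentials with mean zero on each sector, and these have finite codimension. Hence the gradients form a closed subspace of $L^1$.

\begin{definition}
Let $u\in\cM$. A form $\xi\in\cH_u$ is \emph{closed} if, for all $\Lambda$ and $n$, the conditional expectations under $\pi_u$ of $\xi^j(\tau_x\eta)$ and $\xi_k(\omega,\tau_y\eta)$, given the particles in $\Lambda$, form a gradient on $(\Lambda,n)$.
\end{definition}

It suffices to check this for an increasing sequence of cubes that exhausts $\R^d$. Closed forms are a closed subspace of $\cH_u$. It contains every $\dd F$ and every $e^p$. The following converse is proved in Appendix~\ref{S:fock}.

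\begin{proposition}\label{P:closed}
Let $u\in\cM$, let $\xi\in\cH_u$ be closed, and put $p_j=\E_u\xi^j$. Then $p\in W^d$ and $\xi\in e^p+\cX_u$.
\end{proposition}

The next two statements are proved in Appendix~\ref{S:aux}.

\begin{proposition}\label{P:smooth}
The map $\sigma$ is $C^\infty$. For $F\in\cC$ and $q\in W^d$, the function $u\mapsto\|\chi_q^*-e^q-\dd F\|_u$ is continuous on $\cM$. There is a countable subset of $\cC$ whose gradients are dense in $\cX_u$ for every $u\in\cM$.
\end{proposition}

\begin{lemma}\label{L:beta}
Let $F\in\cC$, and let $\beta\in C_c^\infty(\cM)$ be extended by zero to $\cU$. There are $F^\ell\in\cC$, $\ell\ge1$, such that
\[
\|\dd F^\ell-\beta(u)\,\dd F\|_u^2\le C\ell^{-2}(1+|u|)\qquad\text{for all }u\in\cU .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:sigma}]
Smoothness is part of Proposition~\ref{P:smooth}. Translation invariance gives $\E_u(\dd F)^j=0$, so $\E_u(\chi^*_p)^j=p_j$. The lower bound follows from \eqref{eq:sigma2} and Jensen's inequality. If $m=2$, then $\cE_u$ is symmetric, and hence so is $\sigma$.
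\end{proof}

\section{Proof of the hydrodynamic limit, Theorem~\ref{T:hydro}}\label{S:hydro}

We prove a stability estimate for a weakly driven process, since this is also needed for Theorem~\ref{T:ldp}. After stating it, we derive entropy bounds, extract a limit, identify its flux, and compare it with the smooth solution.

\subsection{Preliminary calculations}
For $h:[0,T]\times\T^d\to\R^J$ put $\la h,\eta\ra_N=\sum_{(x,j)\in\eta}h_j(t,x/N)$. A \emph{two-scale function} is
\begin{equation}\label{eq:two}
F(t,\eta)=\la h,\eta\ra_N+\frac1N\sum_l\int_{\T_N}\vartheta_l(t,y/N)F_l(\tau_y\eta)\,dy .
\end{equation}
Here $h$ is smooth and $W$-valued, the sum is finite, the $\vartheta_l$ are smooth, and $F_l\in\cC$. The \emph{form of} $F$ is $\alpha=e^{\nabla h}+\sum_l\vartheta_l\,\dd F_l$.

More generally, a \emph{test form} is a finite sum of bounded local forms multiplied by smooth functions of $(t,x)$. Inside an integral over $y\in\T_N$, such objects are evaluated at $(t,y/N,\tau_y\eta)$. Since $h$ takes values in $W$, Taylor's formula gives, uniformly,
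\begin{equation}\label{eq:taylor}
N\nabla_yF(\eta+\delta_{(y,j)})=\alpha^j+O(N^{-1}),\qquad N\big(F(\eta+z_k^y)-F(\eta+z_0^y)\big)=\alpha_k+O(N^{-1}).
\end{equation}
Let $\cL^F$ be obtained from $\cL$ by giving a particle $(x,j)$ the drift $2N^2D_j\nabla_xF$, and by multiplying the rate of each fast jump $\eta\to\eta'$ by $e^{F(\eta')-F(\eta)}$.

\begin{proposition}\label{P:stab}
Let $\mu,h$ be smooth and $W$-valued, and suppose that $\bar u=ce^\mu$ satisfies
\begin{equation}\label{eq:driven}
\partial_t\Pi\bar u+\dv\bar\cJ=\Pi R(\bar u),\qquad\bar\cJ=-\sigma(\bar u)\nabla\mu+2\sigma_s(\bar u)\nabla h .
\end{equation}
Put $\rho_0=\frac12\min_{t,x,j}\bar u_j$. Let $F$ be a two-scale function and let $\eps\in[0,1]$. Suppose that the form $\alpha$ of $F$ satisfies, for all $(t,x)$ and $u\in\cU$,
\begin{equation}\label{eq:alpha}
\|\alpha\|_u^2\le C_0(1+|u|),\qquad\|\alpha-\chi^*_{\nabla h}\|_u\le\eps\quad\text{if }|u-\bar u(t,x)|\le\rho_0 .
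\end{equation}
Let $f_t$ be the law of the process generated by $\cL^F+L_\lambda$ and started from $\psi_0$. Then $H_N(t)=N^{-d}H(f_t|\psi_t)$ satisfies
\[
\limsup_{N\to\infty}\ \sup_{t\le T}H_N(t)\le e^{CM}(\eps^2+\eps_M)\qquad\text{for every }M\ge1 .
\]
The constant $C$ depends on $F$ only through $C_0$. The numbers $\eps_M$ decay faster than any exponential of $M$, and vanish if $\lambda=0$.
\end{proposition}

For a density $f$ we abbreviate
\[
b_j=f(\eta+\delta_{(y,j)}),\qquad a_k=f(\eta+z_k^y),\qquad\bE[\,\cdot\,]=N^{-d}\int_{\T_N}\E_\pi[\,\cdot\,]\,dy .
\]
The Dirichlet form of $\sqrt f$ and the entropy production, both per unit volume, are
\begin{align*}
\cD(f)&=N^2\,\bE\Big[\sum_jD_jc_j|\nabla_y\sqrt{b_j}|^2+\frac12\int\sum_k(\sqrt{a_{k+1}}-\sqrt{a_k})^2\,d\nu\Big],\\
I(f)&=N^2\,\bE\Big[\sum_jD_jc_j\frac{|\nabla_yb_j|^2}{b_j}+\int\sum_k\Phi(a_k|a_{k+1})\,d\nu\Big].
\end{align*}
Here $\Phi(a|b)=a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$, so $I\ge2\cD$. For vectors, $\Phi$ denotes the sum over the components. For bounded $g^j(y,\eta)$ and $g_k(y,\omega,\eta)$ define
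\[
\cB(f,g)=N\,\bE\Big[\sum_j\nabla_yb_j\cdot g^j+\int\sum_k(a_k-a_0)g_k\,d\nu\Big].
\]
We have $|a_k-a_0|\le2\sqrt{a_0}\,|\sqrt{a_k}-\sqrt{a_0}|+(\sqrt{a_k}-\sqrt{a_0})^2$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:CS}
|\cB(f,g)|\le C\cD(f)^{1/2}\,\bE\Big[\sum_jb_j|g^j|^2+\int a_0\sum_kg_k^2\,d\nu\Big]^{1/2}+\frac CN\cD(f)\|g\|_\infty .
\end{equation}
Put $\mathsf n(f)=1+N^{-d}\E_f|\eta|$ and $Z(f)=\mathsf n(f)+\cD(f)$. Since $|z_0|\le1$, the expectation in \eqref{eq:CS} is at most $C\mathsf n(f)\|g\|_\infty^2$. In particular,
\begin{equation}\label{eq:small}
\bE\Big[\sum_j|\nabla_yb_j|+\int\sum_k|a_k-a_0|\,d\nu\Big]\le\frac CNZ(f).
\end{equation}
No bound on the number of pairs has been assumed here.

Let $G$ be a second two-scale function, with form $\zeta$. Integrate by parts, and use \eqref{eq:gen}, \eqref{eq:taylor} and the fact that the increments of $G$ around a cycle sum to zero. This gives
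\begin{equation}\label{eq:LG}
N^{-d}\E_f[\cL^FG]=-\cB(f,g_\zeta)+\bE\Big[2\sum_jD_jc_jb_j\,\alpha^j\cdot\zeta^j+\int\sum_ka_k\,\delta_k\alpha\,\delta_k\zeta\,d\nu\Big]+O\Big(\frac{Z(f)}N\Big),
\end{equation}
where $g_\zeta^j=D_jc_j\zeta^j$ and $(g_\zeta)_k=-\delta_k\zeta$. The same formula holds for $N^{-d}\E_f[e^{-G}\cL e^G]$, with $\alpha$ replaced by $\zeta/2$.

\subsection{Preliminary entropy bounds}
Let $\psi$ be any Poisson law on $\T_N$. Let $G_y\ge0$ depend only on the particles in the cube of side $\ell\le N$ centered at $y$. Then
\begin{equation}\label{eq:local}
N^{-d}\int_{\T_N}\E_fG_y\,dy\le(2\ell)^dN^{-d}H(f|\psi)+\sup_y\log\E_\psi e^{G_y}.
\end{equation}
To see this, choose at least $(N/2\ell)^d$ points $y_i$ with disjoint cubes. Apply the entropy inequality to $\sum_iG_{y+y_i}$, and average over $y$.

For a slow reaction $(z,z')$ we write
\[
a=f(\eta+z^y),\qquad a'=f(\eta+z'^y),\qquad\varrho=e^{\la\mu,z^y\ra_N-\la\mu,z'^y\ra_N}.
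\]
Given $M\ge1$, put $w=1\wedge\big(M/\eta(y+B_{3r})\big)$ if $|z'|=2$, and $w=1$ otherwise. Finally, let $\tilde g^j=2D_jc_j\alpha^j$ and $\tilde g_k=\delta_{k-1}\alpha-\delta_k\alpha$.

\begin{lemma}\label{L:entropy}
In the setting of Proposition~\ref{P:stab}, the quantities
\[
\sup_{t\le T}N^{-d}H(f_t|1),\qquad\sup_{t\le T}H_N(t),\qquad\int_0^TI(f_t)\,dt,\qquad\int_0^T\bE\Big[\int a\,d\lambda\Big]dt
\]
are bounded as $N\to\infty$. Moreover, uniformly in $t\le T$,
\begin{multline}\label{eq:entropy}
H_N(t)\le\int_0^t\Big\{-I(f_s)+\cB(f_s,\tilde g)-N^{-d}\E_{f_s}\big[\cL^F\la\mu,\eta\ra_N+\partial_s\log\psi_s\big]\\
+\bE\Big[\int(w\varrho a'-a)\,d\lambda\Big]+CH_N(s)+\eps_M\Big\}ds+O(N^{-1}),
\end{multline}
where $C$ and $\eps_M$ do not depend on $F$.
\end{lemma}

\begin{proof}
We start from
\[
\frac d{dt}H(f_t|\psi_t)=\E_{f_t}\big[(\cL^F+L_\lambda)\log(f_t/\psi_t)-\partial_t\log\psi_t\big],
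\]
and justify the computation at the end. Note that $\log\psi_t-\la\mu,\eta\ra_N$ does not depend on $\eta$.

Let $\theta_k=O(N^{-1})$ be the increment of $F$ in step $k$ of a cycle. Then
\[
\sum_ka_ke^{\theta_k}\log\frac{a_{k+1}}{a_k}=-\sum_ke^{\theta_k}\Phi(a_k|a_{k+1})+\sum_k(e^{\theta_k}-1)(a_{k+1}-a_k).
\]
Together with an integration by parts in the diffusion term, this yields
\[
N^{-d}\E_f[\cL^F\log f]\le-\big(1-O(N^{-1})\big)I(f)+\cB(f,\tilde g)+O(Z(f)/N).
\]

The slow reactions contribute $\bE\int a\log(\varrho a'/a)\,d\lambda$. Since $\log x\le wx-1-\log w$,
\[
a\log(\varrho a'/a)\le w\varrho a'-a-a\log w .
\]
The last term vanishes unless $|z'|=2$, and then $|z|\le1$. Put $n_y=\eta(y+B_{5r})$. The Mecke formula and \eqref{eq:local}, with $G_y=\frac12n_y\log n_y\,1_{\{n_y>M\}}$, give
\[
\bE\Big[\int-a\log w\,d\lambda\Big]\le CN^{-d}\int\E_fG_y\,dy\le CH_N+\eps_M,\qquad\eps_M=C\sum_{n>M}\frac{C^nn^{n/2}}{n!}.
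\]
This proves \eqref{eq:entropy} with the error $O(N^{-1})\int_0^t(Z+I)\,ds$.

Now take $M=1$. By \eqref{eq:CS}--\eqref{eq:LG}, the terms containing $\cB$, $\cL^F$ and $\partial_s\log\psi_s$, together with the error, are at most $\frac12I+C\mathsf n$ for large $N$. For any $M$ we have $\bE\int w\varrho a'\,d\lambda\le CM\mathsf n$. Indeed, if a particle has $n'$ others within distance $2r$, each pair containing it receives a weight $w\le1\wedge(M/(n'-1))$. The entropy inequality gives $\mathsf n\le C(1+H_N)$, and also $N^{-d}H(f|1)\le H_N+C\mathsf n$. Gronwall's inequality now yields all four bounds, and hence the error $O(N^{-1})$.

It remains to justify the differentiation. Fix $N$. Suppress the terms of \eqref{eq:gen} with $|\eta|>n$, which removes whole cycles, and condition the initial law on having at most $n+2$ particles. The forward equation becomes a finite uniformly parabolic system. By admissibility, its jump part is bounded on $L^2$ and $L^\infty$. Its solution lies in $L^2_tH^1\cap H^1_tH^{-1}$ and is bounded above and away from zero, so the chain rule applies.

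As $n\to\infty$ these laws converge in total variation, with bounded moments of $|\eta|$, and the initial relative entropy tends to zero. The entropy and the entropy production are lower semicontinuous. Before the Taylor expansion, every other term is, after an integration by parts, the expectation of a function bounded by a polynomial in $|\eta|$. The integrated inequality therefore passes to the limit. It also shows that $\int_0^TI(f_t)\,dt$ is finite, as was needed for the absorption above.
\end{proof}

\subsection{Compactness}
The next result does not use any evolution equation.

\begin{proposition}\label{P:compact}
Let $t_N\le T$ converge to $t_*$. Let $(f^N_t)_{t\le t_N}$ be densities with
\[
\sup_tH(f^N_t|1)\le CN^d,\qquad\int_0^{t_N}\cD(f_t^N)\,dt\le C .
\]
Then there are a subsequence, a measure $\fm(dt,dx,du)$ on $[0,t_*]\times\T^d\times\cU$ with marginal $dt\,dx$, and forms $\xi=\xi(t,x,u)\in\cH_u$, with $\int(|u|+\|\xi\|_u^2)\,d\fm<\infty$, such that the following hold. Write $p_j=\E_u\xi^j$.
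\begin{enumerate}
\item[(a)] If $\vartheta(t,x)$ is continuous, and $g$ is local and measurable with $|g|\le C(1+\eta(B))$ for a ball $B$, then
\[
\int_0^{t_N}\bE[f^N_t\vartheta g]\,dt\to\int\vartheta\,\E_u[g]\,d\fm .
\]
\item[(b)] For every test form $g$,
\[
\int_0^{t_N}\cB(f_t^N,g)\,dt\to\int\E_u\Big[\sum_jv_j\,\xi^j\cdot g^j+\int v^{z_0}\sum_k\xi_kg_k\,d\nu\Big]d\fm .
\]
\item[(c)] $\liminf_N\int_0^{t_N}I(f_t^N)\,dt\ge\int\|\xi\|_u^2\,d\fm$.
\item[(d)] $\int u_j(p_j\cdot\phi+\dv\phi)\,d\fm=0$ for each $j$ and each smooth vector field $\phi(t,x)$.
\item[(e)] At $\fm$-a.e.\ point with $u\in\cM$, we have $p\in W^d$ and $\xi\in e^p+\cX_u$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: local equilibrium.} Let $\mathsf M_N$ be the image of $N^{-d}f_t^N\,dt\,dy\,d\pi$ under $(t,y,\eta)\mapsto(t,y/N,\tau_y\eta)$. Fix a cube $\Lambda$. Apply \eqref{eq:local} with $\psi=1$, first to $\frac12\eta(\Lambda)\log\eta(\Lambda)$ and then to large multiples of indicators. It shows that $\eta(\Lambda)$ is uniformly integrable under $\mathsf M_N$, and that the laws of the configuration in $\Lambda$ have uniformly integrable densities. Hence a subsequence of $\mathsf M_N$ converges weakly to a measure $\mathsf M$. By approximation of $g$ in $L^1(\pi)$, the convergence extends to the functions $\vartheta g$ in (a).

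Let $\vartheta\ge0$. By \eqref{eq:small}, the density of the configuration in $\Lambda$ under $\vartheta\mathsf M_N$ has gradient $O(N^{-1})$ in $L^1$. Its limit is therefore constant on each sector. So under $\vartheta\mathsf M$, given the species counts in any cube, the positions are independent and uniform. The empirical densities in growing cubes have a fixed finite mean, so they are tight. Poisson approximation of the binomial law now shows that the law of $\eta$ is a mixture of the $\pi_u$.

Consequently the asymptotic density $u$ of $\eta$ exists $\mathsf M$-a.e., and $\mathsf M=\fm(dt,dx,du)\,\pi_u(d\eta)$. This proves (a).

The Mecke formula turns $\bE[b_j\vartheta g]$ into the expectation under $f$ of a sum over particles. Grouping the particles into unit cubes, we can apply (a). The same argument applies to $a_k$, and for bounded local $g$ we obtain
\begin{equation}\label{eq:mecke}
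\begin{aligned}
\int\bE[b_j\vartheta g]\,dt&\to\int\vartheta\,v_j\,\E_u[g]\,d\fm,\\
\int\bE\Big[\int a_k\vartheta g\,d\nu\Big]dt&\to\int\vartheta\int v^{z_k}\,\E_u[g]\,d\nu\,d\fm .
\end{aligned}
\end{equation}
In the second line we need either $k=0$, or that $g$ vanish when $\eta(B_{3r})$ is large. In the latter case each particle belongs to a bounded number of contributing pairs, so the growth is again linear.

By \eqref{eq:small}, the limits for $k$ and for $0$ agree. Hence the measures $v^{z_k}\,d\nu\,d\mathsf M$ and $v^{z_0}\,d\nu\,d\mathsf M$ coincide. It follows that $\fm$ is carried by $\cU$.

\emph{Step 2: the limiting form.} By \eqref{eq:CS} and \eqref{eq:mecke},
\[
\limsup_N\Big|\int\cB(f_t^N,g)\,dt\Big|^2\le C\int\E_u\Big[\sum_jv_j|g^j|^2+\int v^{z_0}\sum_kg_k^2\,d\nu\Big]d\fm .
\]
Since $u$ is a function of $\eta$, test forms are dense in the weighted $L^2$ space on the right. A diagonal argument and the Riesz representation theorem give (b). Taking $g^j=\phi$, with all other components zero, and integrating by parts in $y$ gives (d).

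For (c), let $\zeta$ be a test form. We use
\[
\frac{|\nabla b_j|^2}{b_j}\ge\frac2N\nabla b_j\cdot\zeta^j-\frac{b_j|\zeta^j|^2}{N^2},\qquad
\Phi(a_k|a_{k+1})\ge a_k\theta-a_{k+1}(e^\theta-1),
\]
with $\theta=-\delta_k\zeta/N$. Expand the exponential to second order, and apply (b), \eqref{eq:small} and \eqref{eq:mecke}. The lower limit in (c) is then at least $\int(2\la\xi,\zeta\ra_u-\|\zeta\|_u^2)\,d\fm$. Letting $\zeta$ approach $\xi$ proves (c).

\emph{Step 3: closedness.} Fix $(\Lambda,n)$. The gradients are a closed subspace of a separable $L^1$ space. They are therefore the common null space of countably many bounded fields. Let $Y$ be one of these, and let $G$ be a bounded local function of the particles outside $\Lambda$.

For a.e.\ $t$, regard $f_t^N$ as a function of the particles in $y_0+\Lambda$, with the others frozen. It is a potential, so its gradient is annihilated by the translate of $Y$. Multiply this identity by $N\vartheta(t,y_0/N)G(\tau_{y_0}\eta)$, with $\vartheta$ smooth. Then average over $t$, $y_0$ and the frozen particles.

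Take the position of the differentiated particle, or of the cycle, as the new variable of integration. This changes $\vartheta$ by $O(N^{-1})$, so the identity becomes $\int\cB(f_t^N,g)\,dt=O(N^{-1})$ for a test form $g$. Apply (b) and undo the change of variables. We obtain
\[
\int\vartheta\;\E_u[G]\;e^{|\Lambda|\sum_j(c_j-u_j)}\,(X_u,Y)\,d\fm=0 .
\]
Here $(\cdot,\cdot)$ is the pairing of fields. The field $X_u$ consists of the conditional expectations of $\xi$, multiplied by $v^{\eta+\delta_{(x,j)}}$ in the diffusion components and by $v^{\eta+z_0}$ in the cycle components.

The function $\E_u[G]$ can approximate any bounded continuous function of $u$. Hence $(X_u,Y)=0$ a.e., and $X_u$ is a.e.\ the gradient of some potential $F_u$. If $u\in\cM$, then $v^\eta$ is positive, constant on sectors, and unchanged by fast reactions. So $F_u(\eta)/v^\eta$ is a potential for $\xi$. Thus $\xi$ is closed, and (e) follows from Proposition~\ref{P:closed}.
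\end{proof}

Combining the proposition with \eqref{eq:small}, \eqref{eq:LG} and \eqref{eq:mecke}, we find, for two-scale functions $F,G$ with forms $\alpha,\zeta$,
\begin{align}
N^{-d}\int_0^{t_N}\E_{f_t^N}[\cL^FG]\,dt&\to\int\big(-\cE_u(\xi,\zeta)+2\la\alpha,\zeta\ra_u\big)\,d\fm,\label{eq:lim1}\\
N^{-d}\int_0^{t_N}\E_{f_t^N}[e^{-G}\cL e^G]\,dt&\to\int\big(-\cE_u(\xi,\zeta)+\|\zeta\|_u^2\big)\,d\fm,\label{eq:lim2}\\
\int_0^{t_N}\cB(f_t^N,\tilde g)\,dt&\to2\int\la\alpha,\xi\ra_u\,d\fm .\label{eq:lim3}
\end{align}
In our applications $|\eta|$ has finite moments for each $N$, so the left sides are well defined.

\subsection{Identification of the limit}
We return to the laws $f_t$ of Proposition~\ref{P:stab}. By Lemma~\ref{L:entropy}, Proposition~\ref{P:compact} applies to them.

\begin{lemma}\label{L:flux}
At $\fm$-a.e.\ point with $u\in\cM$ there is a flux $\cJ\in W^d$ such that
\[
-\cE_u(\xi,\zeta)+2\la\alpha,\zeta\ra_u=\cJ\cdot q\qquad\text{for all }q\in W^d,\ \zeta\in e^q+\cX_u .
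\]
If $|u-\bar u|\le\rho_0$, then $|\cJ+\sigma(u)p-2\sigma_s(u)\nabla h|\le C\eps$.
\end{lemma}

\begin{proof}
Apply Dynkin's formula to $G=N^{-1}\int\vartheta(t,y/N)F_0(\tau_y\eta)\,dy$, with $F_0\in\cC$. Both $G$ and $\partial_tG$ are $O(N^{d-1})$. A slow reaction changes $G$ by $O(N^{-1})$, and by Lemma~\ref{L:entropy} the expected number of slow reactions is $O(N^d)$. So the left side of \eqref{eq:lim1} tends to zero, and
\[
\int\vartheta\,\big(-\cE_u(\xi,\dd F_0)+2\la\alpha,\dd F_0\ra_u\big)\,d\fm=0 .
\]
By Lemma~\ref{L:beta} we may insert any factor $\beta\in C_c^\infty(\cM)$. Hence the bracket vanishes a.e.\ on $\{u\in\cM\}$. With the countable family of Proposition~\ref{P:smooth}, this shows that $-\cE_u(\xi,\cdot)+2\la\alpha,\cdot\ra_u$ vanishes on $\cX_u$. That is the first claim.

Now take $\zeta=\chi_q^*$. By Proposition~\ref{P:compact}(e) and \eqref{eq:sigma2}, we get $\cJ\cdot q=-q\cdot\sigma(u)p+2\la\alpha,\chi_q^*\ra_u$. The second claim follows from \eqref{eq:alpha} and \eqref{eq:sigma2}.
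\end{proof}

\subsection{Uniqueness of the limiting solution}

\begin{proof}[Proof of Proposition~\ref{P:stab}]
Put $\bar H(t)=\limsup_N\sup_{s\le t}H_N(s)$, which is bounded by Lemma~\ref{L:entropy}. Fix $t$. Choose a subsequence and times $t_N\le t$ that converge, with $H_N(t_N)\to\bar H(t)$. Let $\fm$ and $\xi$ be given by Proposition~\ref{P:compact}.

We first show that
\begin{equation}\label{eq:Phi}
\int\Phi(u|\bar u)\,d\fm\le2^{d+1}\int_0^t\bar H(s)\,ds .
\end{equation}
If $n$ is Poisson with mean $\bar n$, Chernoff's bound shows that $\Phi(n|\bar n)\ge s$ has probability at most $2e^{-s}$. Hence $\E e^{\Phi(n|\bar n)/2}\le3$. Let $\hat u_y$ be the vector of empirical densities in the cube of side $\ell$ at $y$. Apply \eqref{eq:local} to
\[
G_y=\tfrac12\ell^d\big(\Phi(\hat u_y|\E_{\psi_s}\hat u_y)\wedge L\big),
\]
divide by $\ell^d/2$, and integrate in time. Letting $N$, $\ell$ and $L$ tend to infinity, in this order, gives \eqref{eq:Phi}.

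Next we pass to the limit in \eqref{eq:entropy}. Write $\bar v=\bar u/c$. The term $w\varrho a'$ has linear growth, so it converges as in \eqref{eq:mecke}. For the term $-a$, truncation gives an upper bound. The upper limit of the slow contribution is thus at most $\int S_M\,d\fm$, where
\[
S_M=\int\bar v^z\big((u/\bar u)^{z'}\E_u[w]-(u/\bar u)^z\big)\,d\lambda .
\]
When $|z'|=2$ we have $\E_u[w]\le1\wedge(CM/|u|)$. Therefore
\begin{equation}\label{eq:S}
S_M\le CM(1+|u|),\qquad S_M\le(u/\bar u-1)\cdot R(\bar u)+C|u-\bar u|^2 .
\end{equation}

Put $q=\nabla\mu$, so that $\la\mu,\eta\ra_N$ has the form $e^q$. By Proposition~\ref{P:compact}(a),(c), \eqref{eq:lim1} and \eqref{eq:lim3},
\[
\bar H(t)\le\int\big(\Psi_0-(u/\bar u-1)\cdot\partial_t\bar u+S_M\big)\,d\fm+C\int_0^t\bar H\,ds+T\eps_M,
\]
where
\[
\Psi_0=-\cE_u(\xi,\xi-e^q)+2\la\alpha,\xi-e^q\ra_u .
\]
Take $\phi=\bar\cJ_j/\bar u_j$ in Proposition~\ref{P:compact}(d). Since $\nabla\bar u_j=\bar u_jq_j$ and $\int\dv\bar\cJ_j\,dx=0$, we obtain
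\[
\int\sum_j\Big(\frac{u_j}{\bar u_j}\,\bar\cJ_j\cdot(p_j-q_j)+\Big(\frac{u_j}{\bar u_j}-1\Big)\dv\bar\cJ_j\Big)d\fm=0 .
\]
Subtracting this identity replaces the integrand above by $\Psi_1+\Psi_2$, where
\[
\Psi_1=\Psi_0-\sum_j\frac{u_j}{\bar u_j}\,\bar\cJ_j\cdot(p_j-q_j),\qquad
\Psi_2=S_M-(u/\bar u-1)\cdot(\partial_t\bar u+\dv\bar\cJ).
\]
We bound these two terms pointwise.

Suppose that $|u-\bar u|\le\rho_0$. Then $u$ lies in a fixed compact subset of $\cM$. Since $\xi-e^q\in e^{p-q}+\cX_u$, Lemma~\ref{L:flux} gives $\Psi_0=\cJ\cdot(p-q)$. By Theorem~\ref{T:sigma},
\[
\Psi_1\le-(p-q)\cdot\sigma(u)(p-q)+C|p-q|\big(|u-\bar u|+\eps\big)\le C\big(|u-\bar u|^2+\eps^2\big).
\]
The vector $u/\bar u-1$ differs by $O(|u-\bar u|^2)$ from $\log(u/\bar u)\in W$. By \eqref{eq:driven}, $W$ is orthogonal to $\partial_t\bar u+\dv\bar\cJ-R(\bar u)$. So \eqref{eq:S} gives $\Psi_2\le C|u-\bar u|^2$.

Suppose instead that $|u-\bar u|>\rho_0$. This case includes all equilibria on the boundary of the orthant. We use $\cE_u(\xi,\xi)=\|\xi\|_u^2$ and $D_ju_j|p_j|^2\le\|\xi\|_u^2$. With \eqref{eq:lin}, \eqref{eq:alpha}, \eqref{eq:S} and Young's inequality, they give $\Psi_1+\Psi_2\le CM(1+|u|)$.

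In both cases $\Psi_1+\Psi_2\le CM\Phi(u|\bar u)+C\eps^2$. By \eqref{eq:Phi},
\[
\bar H(t)\le CM\int_0^t\bar H(s)\,ds+C(\eps^2+\eps_M),
\]
and Gronwall's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:hydro}]
Take $F=0$, $h=0$ and $\eps=0$ in Proposition~\ref{P:stab}, and let $M\to\infty$. A cutoff is balanced against the Gronwall constant in the same way in \cite{NY}. This proves the first limit.

For each $\delta>0$, Poisson concentration gives $\psi_t(\dist(u^N,\bar u_t)>\delta)\le C_\delta e^{-c_\delta N^d}$, uniformly in $t$. The entropy inequality then yields
\begin{equation}\label{eq:dist}
\E_{f_t}\dist(u^N,\bar u_t)\le\delta+c_\delta^{-1}H_N(t)+o(1),
\end{equation}
which proves the second limit.
\end{proof}

\section{Proof of the fluctuation result, Theorem~\ref{T:ldp}}\label{S:ldp}

We follow the tilting strategy of Kipnis, Olla and Varadhan \cite{KOV}. Throughout this section $\lambda=0$. By \eqref{eq:h}, the pair $(\mu,h)$ satisfies \eqref{eq:driven}.

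We first approximate the corrector. Fix $q\in W^d$ and $\eps>0$. Let $\mathcal K\subset\cM$ be the compact set of equilibria within distance $\rho_0$ of the range of $\bar u$. By Proposition~\ref{P:smooth}, every point of $\mathcal K$ has a neighborhood on which $\|\chi_q^*-e^q-\dd F_l\|_u\le\eps$ for a single $F_l\in\cC$. Choose a finite smooth partition of unity $(\beta_l)$ on $\mathcal K$ subordinate to these neighborhoods. We take $\sum_l\beta_l\le1$, with supports in a fixed compact subset of $\cM$. Then
\begin{equation}\label{eq:approx}
\Big\|\chi_q^*-e^q-\sum_l\beta_l(u)\,\dd F_l\Big\|_u\le\eps\quad\text{on }\mathcal K,\qquad\Big\|\sum_l\beta_l(u)\,\dd F_l\Big\|_u\le C\quad\text{on }\cU,
\end{equation}
with $C$ independent of $\eps\le1$.

\subsection{Lower bound}
Expand $\nabla h(t,x)$ in a basis of $W^d$. Apply \eqref{eq:approx} to each basis vector, and then Lemma~\ref{L:beta} to each term. For every $\eps\in(0,1]$ we obtain a two-scale function $F$ that satisfies \eqref{eq:alpha}, with $C_0$ independent of $\eps$.

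Let $\BQ$ be the law of the process generated by $\cL^F$ and started from $\psi_0$. Proposition~\ref{P:stab} with $M=1$ gives $\bar H(T)\le C\eps^2$. By \eqref{eq:dist} and Markov's inequality, for fixed $\delta$,
\[
\liminf_N\BQ(O_\delta)\to1\qquad\text{as }\eps\to0 .
\]
Girsanov's formula and \eqref{eq:taylor} give
\[
N^{-d}H(\BQ|\BP)=\int_0^T\bE\Big[\sum_jD_jc_jb_j|\alpha^j|^2+\frac12\int\sum_ka_k(\delta_k\alpha)^2\,d\nu\Big]dt+O(N^{-1}).
\]
Along the subsequences of Proposition~\ref{P:compact}, with $t_N=T$, this converges to $\int\|\alpha\|_u^2\,d\fm$. By \eqref{eq:Phi}, $\int\Phi(u|\bar u)\,d\fm\le C\eps^2$. So \eqref{eq:alpha} and \eqref{eq:sigma2} show that the limit is at most $\cI(\bar u)+C\eps$. Finally,
\[
\log\BP(O_\delta)\ge-\frac{H(\BQ|\BP)+\log2}{\BQ(O_\delta)} .
\]
Letting $N\to\infty$ and then $\eps\to0$ gives $\liminf_NN^{-d}\log\BP(O_\delta)\ge-\cI(\bar u)$ for every $\delta>0$.

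\subsection{Upper bound}
Suppose that the upper bound fails. Then there are $\delta_N\to0$, along a subsequence, such that $\BQ=\BP(\,\cdot\,|O_{\delta_N})$ satisfies
\begin{equation}\label{eq:contra}
\limsup_NN^{-d}H(\BQ|\BP)<\cI(\bar u).
\end{equation}
Let $f_t$ be the marginals of $\BQ$.

\emph{Step 1: compactness.} Let $\BP_\pi$ be the law of the stationary process started from $\pi$. The entropy inequality gives $\E_\BQ|\eta_0|\le CN^d$. Hence
\[
H(f_t|1)\le H(\BQ|\BP_\pi)=H(\BQ|\BP)+\E_\BQ\log\psi_0(\eta_0)\le CN^d .
\]
For bounded $V$, the Feynman--Kac semigroup of $\cL+V$ has norm at most $e^{t\Theta(V)}$ on $L^2(\pi)$, where
\[
\Theta(V)=\sup_f\{\E_fV-N^d\cD(f)\}.
\]
This is the usual energy estimate \cite[Appendix 1]{KL}, and it does not require reversibility. Since $\cD$ is convex and lower semicontinuous on $L^1$, we also have $N^d\cD(f)=\sup_V\{\E_fV-\Theta(V)\}$.

Apply the entropy inequality to $\int_0^TV_t(\eta_t)\,dt$, with $V_t$ constant on each interval $\Delta$ of a partition. Optimizing over $V$ gives $\sum_\Delta|\Delta|\,\cD(f_\Delta)\le N^{-d}H(\BQ|\BP_\pi)$, where $f_\Delta$ is the average of $f_t$ over $\Delta$. Refining the partition gives $\int_0^T\cD(f_t)\,dt\le C$. To avoid unbounded rates in this argument, use the truncation in the proof of Lemma~\ref{L:entropy}. It gives the bound for each truncated Dirichlet form, and these increase to $\cD$.

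Thus Proposition~\ref{P:compact} applies, with $t_N=T$.

\emph{Step 2: $u=\bar u(t,x)$ holds $\fm$-a.e.} Divide $\T_N$ into cubes of side $\eps N$, where $1/\eps$ is an integer. Let $\hat f_t$ be the conditional expectation of $f_t$ under $\pi$, given the species counts in these cubes. Given the counts, the positions under $\hat f_t$ are independent and uniform in their cubes. The logarithmic Sobolev inequality on an interval tensorizes, so
\[
H(f_t|\hat f_t)\le C\eps^2N^d\cD(f_t).
\]

Let $\vartheta$ be continuous and let $g$ be bounded and local. The quantity $X=\int\vartheta(t,y/N)g(\tau_y\eta)\,dy$ changes by a bounded amount when one particle is moved. Apply the bounded differences inequality and the entropy inequality to $\pm\eps X$, conditionally on the counts. This gives
\[
|\E_{f_t}X-\E_{\hat f_t}X|\le\eps^{-1}H(f_t|\hat f_t)+C\eps\,\E_{f_t}|\eta|\le C\eps N^dZ(f_t).
\]
Since $\delta_N\to0$, the empirical densities in the cubes converge, in $dt\otimes\BQ$-measure, to the averages of $\bar u_t$ over those cubes. The local law under $\hat f_t$ therefore converges to the Poisson law with these averages as intensities. Letting $N\to\infty$ and then $\eps\to0$, we find
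\[
\int\vartheta\,\E_u[g]\,d\fm=\iint\vartheta\,\E_{\bar u(t,x)}[g]\,dx\,dt .
\]
This proves the claim. Parts (d) and (e) of Proposition~\ref{P:compact} now give $p=\nabla\mu$ and $\xi\in e^{\nabla\mu}+\cX_{\bar u}$.

\emph{Step 3: the cost.} Let $G$ be a two-scale function that vanishes for $t$ near $0$ and $T$. Let $\la h',\eta\ra_N$ be its linear part and $\zeta$ its form. The associated exponential local martingale has $\BP$-expectation at most one. The entropy inequality gives
\[
H(\BQ|\BP)\ge-\int_0^T\E_{f_t}\big[\partial_tG+e^{-G}\cL e^G\big]\,dt .
\]
By \eqref{eq:lim2} and Step 2,
\[
\liminf_NN^{-d}H(\BQ|\BP)\ge\iint\big(h'\cdot\partial_t\bar u+\cE_{\bar u}(\xi,\zeta)-\|\zeta\|_{\bar u}^2\big)\,dx\,dt .
\]
Use \eqref{eq:approx}, with the coefficients $\beta_l(\bar u(t,x))$, to let $\zeta$ tend uniformly to $\chi^*_{\nabla h'}$. By \eqref{eq:sigma2} and \eqref{eq:h}, the right side tends to
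\[
\iint\big(2\nabla h'\cdot\sigma_s(\bar u)\nabla h-\nabla h'\cdot\sigma_s(\bar u)\nabla h'\big)\,dx\,dt .
\]
Let $h'$ be $h$ multiplied by a cutoff in time, and let the cutoff increase to one. The last expression tends to $\cI(\bar u)$. This contradicts \eqref{eq:contra} and completes the proof of Theorem~\ref{T:ldp}. \qed

\appendix

\section{Fock space representation of closed forms}\label{S:fock}

Fix $u\in\cM$. Constants in the appendices are locally uniform in $u$ and independent of the degree $n$. Write $\bx_i=(x_i,j_i)$ and $\mathsf D_\bx G(\eta)=G(\eta+\delta_\bx)-G(\eta)$. The kernels $T_nG=\E_u[\mathsf D_{\bx_1}\cdots\mathsf D_{\bx_n}G]$ identify $L^2(\pi_u)$ with the symmetric Fock space, and
\[
\E_uG^2=\sum_{n\ge0}\frac1{n!}\|T_nG\|^2_{L^2(u^{\otimes n})}.
\]
Accordingly, a form splits into components $\xi_{(n)}$ of degree $n\ge0$. Different degrees are orthogonal for $\cE_u$. All norms of kernels below include the factorial belonging to their degree.

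Let $\varphi=(\varphi_n)_{n\ge1}$ be a sequence of symmetric, translation invariant functions of $n$ particles. For $i=1,2$ put
\[
\mathsf B_i\varphi_n(\omega,k;\,\cdot\,)=\sum_{z\subset z_k,\ |z|=i}\varphi_n(z,\cdot)-\sum_{z\subset z_0,\ |z|=i}\varphi_n(z,\cdot).
\]
Write $\nabla\varphi_n$ for $\nabla_{x_1}\varphi_n$ at $x_1=0$. Let $\dd\varphi$ be the formal form whose component of degree $n-1$ is
\begin{equation}\label{eq:dphi}
(\dd\varphi)_{(n-1)}=\big(\nabla\varphi_n,\ \mathsf B_1\varphi_n+\mathsf B_2\varphi_{n+1}\big).
\end{equation}
This is the gradient of the formal function with kernels $\varphi_n$. Indeed, $G(\eta+z)-G(\eta)$ is the sum of the iterated differences of $G$ over the nonempty subsets of $z$.

For $n\ge2$ and fixed species, $\varphi_n$ is a function of $d(n-1)\ge3$ relative coordinates. Let $\dot H^1$ be the completion of $C_c^\infty$ in these coordinates for the $L^2$ norm of the gradient. Every function with square integrable gradient differs by a unique constant from an element of $\dot H^1$. Moreover, $\dot H^1$ embeds in a Lebesgue space with finite exponent.

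Regard $\varphi_n((0,\cdot),\bx_2,\dots,\bx_n)$ as a vector in $\R^J$, and let $\Pi^\perp\varphi_n$ be its projection onto $W^\perp$. Let $V_n$ be the Hilbert space of kernels in $\dot H^1$, or of constants if $n=1$, for which
\[
\tn{\varphi_n}^2=\|\nabla\varphi_n\|^2+\|\Pi^\perp\varphi_n\|^2<\infty .
\]
In $V_1$ we identify vectors that differ by an element of $W$.

\begin{lemma}\label{L:hardy}
For kernels in $\dot H^1$, and for constants if $n=1$,
\begin{equation}\label{eq:hardy}
\|\mathsf B_2\varphi_n\|^2\le Cn\|\nabla\varphi_n\|^2,\qquad C^{-1}\tn{\varphi_n}\le\|\nabla\varphi_n\|+\|\mathsf B_1\varphi_n\|\le C\tn{\varphi_n}.
\end{equation}
Moreover, $\dd V_n\subset\cX_u$.
\end{lemma}

\begin{proof}
By admissibility and translation invariance,
\[
\|\mathsf B_2\varphi_n\|^2\le\frac C{(n-2)!}\sum_{j_1,j_2}\int_{|x_2|\le2r}\int|\varphi_n((0,j_1),(x_2,j_2),\cdot)|^2\,du^{\otimes(n-2)}\,dx_2 .
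\]
Apply Hardy's inequality in $x_2\in\R^d$, and then exchange the first two particles. Since $\|\nabla\varphi_n\|^2$ carries the factor $1/(n-1)!$, this proves the first bound.

Moving the first argument of $\varphi_n$ from a point of $B_r$ to the origin changes the kernel by at most $Cr\|\nabla\varphi_n\|$ in $L^2$. Up to such errors, $\mathsf B_1\varphi_n$ equals $([z_k]-[z_0])\cdot\varphi_n((0,\cdot),\cdot)$. The finitely many vectors $[z_k]-[z_0]$ that occur with positive $\nu$-measure span $W^\perp$. This proves the second bound.

Now let $\varphi_n\in V_n$. Multiply it by a smooth symmetric cutoff of the relative positions at scale $L$. By Hardy's inequality in $\R^{d(n-1)}$ and dominated convergence, the product converges to $\varphi_n$ in $V_n$ as $L\to\infty$. We may then mollify in each position. So, by \eqref{eq:hardy}, it suffices to treat smooth kernels with compact support in the relative coordinates.

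Such a kernel is the integral over translations of a smooth symmetric kernel with compact support. The latter is a $C^1$ limit of linear combinations of tensor powers $\phi^{\otimes n}$, with supports in a fixed cube. The multiple integral of $\phi^{\otimes n}$ is a polynomial in the variables $\la\phi^i,\eta\ra$. Smooth truncations of this polynomial belong to $\cC$, and their gradients converge by dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:closed}]
\emph{Step 1: kernel identities.} Put
\[
\mathsf g_n(\bx_1;\bx_2,\dots,\bx_n)=T_{n-1}[\xi^{j_1}\circ\tau_{x_1}](\bx_2,\dots,\bx_n),\qquad\mathsf h_n=T_n[\xi_k(\omega,\cdot)].
\]
We claim that, in the sense of distributions,
\begin{enumerate}
\item[(i)] the differential form $\sum_i\mathsf g_n(\bx_i;(\bx_l)_{l\neq i})\cdot dx_i$ is closed on $\R^{dn}$;
\item[(ii)] $\nabla_{x_1}\mathsf h_n=\mathsf B_1\mathsf g_{n+1}(\bx_1;\cdot)+\mathsf B_2\mathsf g_{n+2}(\bx_1;\cdot)$ for $n\ge1$.
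\end{enumerate}
For arguments in a cube $\Lambda$, the kernels are unchanged if $\xi$ is replaced by its conditional expectation given the particles in $\Lambda$. Insert $1_{\{\eta(\Lambda)\le L\}}$ in the expectations that define them, and let $F$ be a potential on $(\Lambda,L+n+2)$. The truncated $\mathsf g_n$ are then the partial gradients of
\[
\varphi_n^L=\E_u\big[1_{\{\eta(\Lambda)\le L\}}\mathsf D_{\bx_1}\cdots\mathsf D_{\bx_n}F\big].
\]
For a.e.\ location of the cycle, the truncated $\mathsf h_n$ is $\mathsf B_1\varphi^L_{n+1}+\mathsf B_2\varphi^L_{n+2}$. So (i) and (ii) hold for the truncated kernels. As $L\to\infty$ these converge in $L^1$, by the Mecke formula, admissibility and $\xi\in L^2$. Translation covariance lets us place the cycle at the origin. This proves the claim.

\emph{Step 2: positive degrees.} Let $n\ge2$. By (i), there is a function $\varphi_n$ whose partial gradients are given by $\mathsf g_n$. These gradients are translation invariant, so $\sum_i\nabla_{x_i}\varphi_n$ is constant. This sum is also square integrable in the relative coordinates, and hence vanishes. Thus $\varphi_n$ is translation invariant. We normalize it to lie in $\dot H^1$. By uniqueness of the normalization, it is symmetric.

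By (ii), for $n\ge1$ the function $\mathsf h_n-\mathsf B_1\varphi_{n+1}-\mathsf B_2\varphi_{n+2}$ does not depend on the positions. It is a sum of functions in Lebesgue spaces on $\R^{dn}$ with finite exponents, so it is zero.

Put $\varphi_1=0$. We have shown that $\xi$ and $\dd\varphi$ agree in every positive degree. Hence $\dd\varphi\in\cH_u$. By \eqref{eq:hardy}, each $\varphi_n$ lies in $V_n$.

Let $\theta$ be a Lipschitz function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\varphi_n^{[L]}=\theta(n/L)\varphi_n$. By \eqref{eq:dphi},
\[
(\dd\varphi^{[L]})_{(n-1)}=\theta\Big(\frac nL\Big)(\dd\varphi)_{(n-1)}+\Big(\theta\Big(\frac{n+1}L\Big)-\theta\Big(\frac nL\Big)\Big)\big(0,\mathsf B_2\varphi_{n+1}\big).
\]
By \eqref{eq:hardy}, the squared norms of the last terms sum to at most
\[
CL^{-2}\sum_{n\le2L+1}n\|\nabla\varphi_n\|^2\le CL^{-1}\|\xi\|_u^2 .
\]
So $\dd\varphi^{[L]}\to\dd\varphi$, and Lemma~\ref{L:hardy} gives $\dd\varphi\in\cX_u$.

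\emph{Step 3: degree zero.} The form $\xi'=\xi-\dd\varphi$ is closed and does not depend on $\eta$. Its diffusion components are the $p_j$. Its potential on $(\Lambda,n)$ is therefore $\ell_p(\eta)+A_n([\eta])$, for some function $A_n$. With $s=[z_k]-[z_0]$, this means that
\[
\xi'_k(\omega)=\ell_p(z_k)-\ell_p(z_0)+y\cdot\sum_js_jp_j+A_n(l+[z_k])-A_n(l+[z_0])
\]
for a.e.\ $(y,\omega)$ and all $l\in\mathbb N^J$ with $\sum_jl_j\le n-2$.

The dependence on $y$ forces $p\in W^d$. The identity then shows that $\xi'_k-(e^p)_k$ is a function $A(s)$ of $s$ alone. It also shows that $A(s)=A_n(l+s)-A_n(l)$ whenever all $l_j\ge2$ and $\sum_jl_j\le n-2$.

An integer relation $\sum_sn_ss=0$ among the reaction vectors gives a closed path in $\mathbb Z^J$. Start it far from the boundary of the orthant, and take $n$ large. Summing the increments of $A_n$ gives $\sum_sn_sA(s)=0$. Hence $A$ extends to a homomorphism on the lattice generated by the reaction vectors, and so to a linear functional $s\mapsto\varphi_1'\cdot s$ on $\R^J$. Thus $\xi'=e^p+\dd\varphi_1'$ with $\varphi'_1\in V_1$, which completes the proof.
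\end{proof}

Exact forms are closed and have $p=0$. The proof therefore also shows that $\bigcup_L\dd V^L$ is dense in $\cX_u$, where $V^L=\bigoplus_{n\le L}V_n$.

\section{Auxiliary results}\label{S:aux}

\begin{proof}[Proof of Proposition~\ref{P:smooth}]
\emph{Step 1: a fixed Hilbert space.} Apply the Gram--Schmidt procedure, for the weights $u_j$, to a basis of $\R^J$ that begins with a basis of $W$. This gives matrices $U(u)$, smooth in $u$, such that $|Ub|^2=\sum_ju_jb_j^2$ and $UW=W$.

Apply $U$ to the species index of each Fock variable of a form. This identifies all the spaces $\cH_u$ with one graded Hilbert space $\hat\cH$. On it, $\cE_u$ is bounded, coercive, diagonal in the degree and smooth in $u$. The form $e^p$ does not depend on $u$.

Likewise, apply $U$ to all $n$ species indices of $\varphi_n$. Since $UW=W$, this identifies the spaces $V_n$ for different $u$, with constants uniform in $n$. The gradient becomes $\dd=\dd_1+\dd_2$, where
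\[
\dd_1=(\nabla,\mathsf B_1)(U^{-1}\otimes\mathrm{Id}),\qquad\dd_2=(0,\mathsf B_2)(U^{-1}\otimes U^{-1}\otimes\mathrm{Id}).
\]
All derivatives of $U^{-1}$ map $W$ into $W$. By \eqref{eq:hardy}, $\dd_1$ is bounded below on $V_n$, and $\dd_1$ and each of its derivatives in $u$ are bounded, uniformly in $n$. Also, $\dd_2\varphi_n$ and each of its derivatives have norm at most $C\sqrt n\,\|\nabla\varphi_n\|$.

\emph{Step 2: a weighted estimate.} For real $s$ put
\[
\tn\varphi_s^2=\sum_nn^{2s}\tn{\varphi_n}^2,\qquad\|\xi\|_s^2=\sum_n(n+1)^{2s}\|\xi_{(n)}\|^2 .
\]
We have $\|\nabla\varphi_n\|\le C\|(\dd\varphi)_{(n-1)}\|$ and $\dd_1\varphi_n=(\dd\varphi)_{(n-1)}-\dd_2\varphi_{n+1}$. Hence, for $\varphi\in V^L$,
\begin{equation}\label{eq:loss}
\tn\varphi_s\le C_s\|\dd\varphi\|_{s+1/2}.
\end{equation}
We claim that for $s\ge0$ and $\varphi\in V^L$, uniformly in $L$,
\begin{equation}\label{eq:claim}
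|\cE_u(\dd\varphi,\dd\varphi')|\le A\tn{\varphi'}_{-s-1/2}\ \text{ for all }\varphi'\in V^L\quad\Longrightarrow\quad\|\dd\varphi\|_s\le C_sA .
\end{equation}
Take $\varphi'_n=w_n^2\varphi_n$ with $w_n=(n+n_0)^s$. Then
\[
(\dd\varphi')_{(n-1)}=w_n^2(\dd\varphi)_{(n-1)}+(w_{n+1}^2-w_n^2)\,\dd_2\varphi_{n+1}.
\]
The last term has norm at most $C_sn_0^{-1/2}w_nw_{n+1}\|(\dd\varphi)_{(n)}\|$. For $n_0$ large, depending on $s$, it is absorbed by coercivity. We obtain $\|\dd\varphi\|_s^2\le C_sA\tn\varphi_{s-1/2}$, and \eqref{eq:loss} gives \eqref{eq:claim}.

\emph{Step 3: Galerkin approximation.} Let $\varphi^L(u)\in V^L$ solve
\[
\cE_u(e^p+\dd\varphi^L,\dd\varphi')=0\qquad\text{for all }\varphi'\in V^L .
\]
By \eqref{eq:loss} this problem is coercive on $V^L$, so $\varphi^L$ exists and is smooth in $u$. The functional $\cE_u(e^p,\dd\varphi')$ involves only $\varphi_1'$ and $\varphi_2'$. By \eqref{eq:claim} and \eqref{eq:loss}, every norm $\tn{\varphi^L}_s$ is bounded uniformly in $L$.

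Differentiate the equation $i$ times in $u$. Then $\partial^i\varphi^L$ satisfies the hypothesis of \eqref{eq:claim} with
\[
A=C_s\Big(1+\sum_{i'<i}\tn{\partial^{i'}\varphi^L}_{s+3/2}\Big).
\]
By induction, all derivatives of $\varphi^L$ are bounded in all these norms. So all derivatives of $e^p+\dd\varphi^L$ are bounded in $\hat\cH$, uniformly in $L$.

Since $\bigcup_L\dd V^L$ is dense in $\cX_u$, C\'ea's lemma gives $e^p+\dd\varphi^L\to\chi_p$ for each $u$. Hence $u\mapsto\chi_p\in\hat\cH$ is smooth, and so is $\sigma$. The same proof applies to $\chi_p^*$.

Finally, let $G$ be bounded and local. Its kernels $T_nG$ are bounded by $2^n\|G\|_\infty$, are supported in the $n$th power of a fixed cube, and are continuous in $u$. By dominated convergence, $u\mapsto\dd F\in\hat\cH$ is continuous for each $F\in\cC$. This gives the second assertion. The third follows because $C(\cM;\hat\cH)$ is separable and metrizable for locally uniform convergence.
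\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:beta}]
The map $\mu\mapsto\Pi ce^\mu$ is the gradient of a function on $W$ with positive definite Hessian. So $\Pi$ maps $\cM$ diffeomorphically onto an open subset of $W$. We can thus write $\beta(u)=\beta_1(\Pi u)$ on $\cM$, with $\beta_1\in C_c^\infty(W)$. Choose $\beta_2\in C_c^\infty((0,\infty)^J)$ equal to one near the support of $\beta$, and put $\tilde\beta(u)=\beta_1(\Pi u)\beta_2(u)$. At every point of $\cU$ we have $\tilde\beta=\beta$ and $\nabla\tilde\beta\in W$.

Let $\theta$ be a smooth even probability density with compact support, and let $\theta_\ell=\ell^{-d}\theta(\cdot/\ell)$. Put
\[
u_j^\ell(\eta)=\sum_{(x,j)\in\eta}\theta_\ell(x),\qquad F^\ell=F\,\tilde\beta(u^\ell).
\]
For every compactly supported Lipschitz function $g$,
\begin{equation}\label{eq:lln}
\sup_u\E_u|g(u^\ell)-g(u)|^2\le C\ell^{-d}.
\end{equation}
For bounded $u$ this is a variance estimate. For large $u$ it follows from Chebyshev's inequality.

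We compute $\dd F^\ell$ by the product rule. The factor $F(\tau_y\eta)$ is affected only for $y$ in a bounded set. By \eqref{eq:lln}, it contributes $\beta(u)\,\dd F$ up to an error $O(\ell^{-d/2})$ in $L^2(\pi_u)$.

The factor $\tilde\beta(u^\ell(\tau_y\eta))$ is affected only for $|y|\le C\ell$. Its gradient in the position of a particle is $O(\ell^{-d-1})$. Its increment from $z_0$ to $z_k$ is
\[
\theta_\ell(y)\,([z_k]-[z_0])\cdot\nabla\tilde\beta(u^\ell(\tau_y\eta))+O(\ell^{-d-1}).
\]
Since $([z_k]-[z_0])\cdot\nabla\tilde\beta(u)=0$, integration in $y$ and \eqref{eq:lln} show that this factor contributes $O(\ell^{-1})$ in $L^2(\pi_u)$. The weights in $\|\cdot\|_u^2$ are at most $C(1+|u|)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:strict}]
For the cycles \eqref{eq:excycle} we have $p_C=p_A+p_B$, $(e^p)_1=b\cdot y$ and $v^{z_0}d\nu=u_Au_BK(y)\,dy$. Since $\cE_u$ is symmetric, $\sigma[p]$ is the infimum of $\|e^p+\dd\varphi\|_u^2$ over $\varphi\in\bigcup_LV^L$. Put
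\[
g(y)=\varphi_2((y,A),(0,B)),\qquad s=\varphi_1(A)+\varphi_1(B)-\varphi_1(C).
\]

The choice $\varphi=0$ gives $\sigma_{\rm MF}[p]$. The first variation there, in the direction $g$, is $2u_Au_B\int K(y)(b\cdot y)g(y)\,dy$. If $b\ne0$, this is nonzero for some $g\in C_c^\infty$. Hence $\sigma[p]<\sigma_{\rm MF}[p]$.

For the lower bound, keep only the components of degree zero and the $AB$ diffusion components of degree one. By \eqref{eq:dphi},
\begin{equation}\label{eq:twobody}
\sigma[p]\ge\sigma_{\rm MA}[p]+u_Au_B\inf_{g\in\dot H^1,\ s\in\R}\int\Big((D_A+D_B)|\nabla g|^2+K\,(b\cdot y+g+s)^2\Big)dy .
\end{equation}
If this infimum were zero, Hardy's inequality would force $g\to0$ in $L^2(K\,dy)$ along a minimizing sequence. Then $b\cdot y$ would be constant on a set of positive measure. This is impossible for $b\ne0$.

After the rescaling by $\gamma$, the same bounds hold for $\gamma^{-1}\sigma^\gamma$, with $D_A+D_B$ replaced by $\gamma(D_A+D_B)$ in \eqref{eq:twobody}. Since $K$ is even, $\int K\,(b\cdot y)\,dy=0$. By Hardy's inequality, the integral in \eqref{eq:twobody} is then at least
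\[
\int K\,(b\cdot y)^2\,dy+\gamma(D_A+D_B)\|\nabla g\|_{L^2}^2-C|b|\,\|\nabla g\|_{L^2}\ge\int K\,(b\cdot y)^2\,dy-\frac{C|b|^2}\gamma .
\]
This proves the last assertion.
\end{proof}

\end{document}
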